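\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbf D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sT}{\mathsf T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Mod}{\operatorname{Mod}}
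\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Spl}{\operatorname{Spl}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\numberwithin{equation}{section}
\begin{document}

\title{Noncommutative abelian surfaces as semiorthogonal components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14F08, 14D20, 14J42}
\maketitle

\section{Introduction}

Let $X$ be a complex abelian surface, $\D(X)$ its bounded derived category of coherent sheaves and $(H^{ev}(X,\Z),\langle\;,\;\rangle)$ its Mukai lattice. We write a Mukai vector as $v=r+\xi+a\omega$, with $\xi\in\NS(X)$ and $\omega$ the class of a point. Suppose that $v$ is primitive, $r>0$ and $\langle v^2\rangle\geq 6$, and let $M_H(v)$ be the moduli space of stable sheaves for a general polarization $H$. Yoshioka \cite{Y} proved that the albanese fiber $K_H(v)$ of $M_H(v)$ is deformation equivalent to a generalized Kummer variety, and that its second cohomology is $v^\perp$.

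Polarized manifolds of this deformation type have four moduli, while polarized abelian surfaces have three. To obtain the missing parameter one deforms the category $\D(X)$.

\begin{defn}
Let $(T,0)$ be a pointed smooth connected affine variety. A \emph{deformation} of $\D(X)$ over $T$ is a category $\cA=\Perf(A)$, where $A$ is a smooth proper dg algebra over $\cO(T)$, together with an equivalence $\cA_0\simeq\D(X)$. Let $N(\cA)$ be the lattice of Mukai vectors which remain Hodge along $T$ (see 1.3). We call $\cA$ \emph{polarized} if $N(\cA)$ has rank at least $2$ and contains a vector of positive square.
\end{defn}

The lattice $N(\cA)$ contains the Mukai vector of every object which deforms over $T$. The fibers $\cA_t$ are called \emph{noncommutative abelian surfaces}. Bayer, Perry, Pertusi and Zhao have announced a construction of such families in which the general polarized manifold of generalized Kummer type appears as the albanese fiber of a moduli space of stable objects (\cite[Thm.~5.23, Cor.~5.24]{Pt}; see also \cite{BMS}).

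The model for this picture is the K3 category of a cubic fourfold \cite{Ku}, \cite{BLM}. That category is \emph{geometric}: it is a semiorthogonal component of the derived category of a smooth projective variety. Noncommutative abelian surfaces come with no ambient variety. Orlov \cite{O} asked whether every smooth proper category is geometric, and \cite[sect.~1, Ex.~3.20]{Pt} singles out noncommutative abelian surfaces as a potential counterexample. The question also matters in practice, since Perry's Hodge theory of categories and his semiregularity theorem \cite{P1}, \cite{P2} are stated for families of geometric origin. He proves in \cite{P2} that many invariant categories have this property.

In this paper we prove the following.

\begin{thm}\label{thm:main}
Let $X$ be an abelian surface and $\cA$ a polarized deformation of $\D(X)$ over $(T,0)$.
\begin{enumerate}
\item[(1)] For every $t$ in an analytic neighborhood of $0$, the category $\cA_t$ is a semiorthogonal component of $\D(Y)$ for a smooth projective variety $Y$.
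\item[(2)] There are a dominant \'etale morphism $T'\to T$, a smooth projective morphism $\mathcal Y\to T'$ and a fully faithful $T'$-linear functor $\cA_{T'}\to\Perf(\mathcal Y)$. In particular, $\cA_t$ is geometric for all $t$ in a dense Zariski open subset of $T$.
\end{enumerate}
\end{thm}

In the announced families, stable objects of every class in a positive lattice of rank $2$ deform over the base. These families are therefore polarized, and we get the following consequence. It is the only statement here which depends on the announcement.

\begin{cor}
Grant \cite[Thm.~5.23, Cor.~5.24]{Pt}. Then, in every dimension and for every polarization $h$, a general deformation of $(K_H(v),h)$ is the albanese fiber of a moduli space of stable objects in a $2$-Calabi--Yau semiorthogonal component of the derived category of a smooth projective variety.
\end{cor}

The variety $Y$ comes from Orlov's gluing construction, and we do not claim that it is Fano. We also make no claim about the fibers outside the two open sets of Theorem \ref{thm:main}.

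Section 1 contains notation and the results which we quote. In section 2 we reduce geometricity to an identity in $K$-theory. For a smooth proper category $\cC$, let $I(\cC)\subset\Z$ be the ideal of those $d$ for which $d[\id]\in K_0(\Fun(\cC,\cC))$ is an integral combination of functors factoring through derived categories of smooth projective varieties. Then $\cC$ is geometric if $1\in I(\cC)$. When the varieties are points, this follows from Efimov's work on the Wall finiteness obstruction \cite{E}, and our argument is a relative form of his.

Let us explain how we show that $1\in I(\cA_t)$. Two varieties survive the deformation, although $X$ does not. They are the two factors of the Bogomolov decomposition of $M_H(v)$.
\begin{enumerate}
\item[(a)] $K_H(v)$ deforms to a manifold $K_t$ of dimension $2n=\langle v^2\rangle-2$. Its universal object gives a functor $\Phi$ with $\Phi^R\Phi\cong\bigoplus_{i=0}^{n-1}\id[-2i]$. Hence $n\in I(\cA_t)$.
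\item[(b)] $X\times\widehat X$ deforms to a variety $J_t$ of autoequivalences of $\cA_t$. It shows that every value of the Euler form of $\cA_t$ lies in $I(\cA_t)$.
\end{enumerate}
For a suitable $v$ these integers are coprime.

In section 3 we prove the formula in (a) for $t=0$. The rank one case is due to Meachan \cite{Me}, after Addington \cite{A}, who treated Hilbert schemes of K3 surfaces. We pass to higher rank by one of Yoshioka's Fourier--Mukai isomorphisms and by twistor deformations. The use of twistor deformations for such a question goes back to Markman and Mehrotra \cite{MM}. In section 4 we construct $K_t$ and $J_t$ and prove Theorem \ref{thm:main}. Section 5 is an appendix. It proves the case of the semiregularity theorem which we need, without assuming geometric origin.

\section{Preliminaries}

\noindent{\it Notation.}
We work over $\C$. Categories are idempotent complete stable $\C$-linear $\infty$-categories, and tensor products, limits and colimits are derived. For a dg algebra $R$, $\Mod(R)$ is the category of right modules. The right adjoint of $\Phi$ is $\Phi^R$. For a Mukai vector $v=r+\xi+a\omega$ we set $\ell(v):=\gcd(r,\xi)$.

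\subsection{Smooth proper categories}
Functors between smooth proper categories are given by perfect bimodules and have both adjoints. So a smooth proper category is geometric as soon as it has a fully faithful functor to a geometric category. Over a smooth category, a module with finite dimensional values is perfect. We use three further results.
\begin{enumerate}
\item[(F1)] A proper category with a semiorthogonal decomposition into geometric categories is geometric \cite[Thm.~4.15]{O}.
\item[(F2)] A smooth proper dg algebra is a compact object of the $\infty$-category of dg algebras \cite[Cor.~2.12, 2.13]{TV}.
\item[(F3)] Let $\mathcal D$ be a dense triangulated subcategory of $\mathcal D'$. An object of $\mathcal D'$ lies in $\mathcal D$ if and only if its class is in the image of $K_0(\mathcal D)$ \cite[Thm.~2.1]{Th}.
\end{enumerate}

\subsection{Moduli spaces of stable sheaves}
Let $v$ be primitive with $r>0$ and $\langle v^2\rangle>0$, and let $H$ be general. By \cite[Thm.~0.1, 0.2, sect.~4.1]{Y}, $M_H(v)$ is a non-empty connected smooth projective variety with smooth albanese map. If $\langle v^2\rangle=2n+2\geq6$, then $K_H(v)$ is an irreducible symplectic manifold of dimension $2n$, and the Mukai homomorphism $\theta_v:v^\perp\to H^2(K_H(v),\Z)$ is an isomorphism.

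Call $v$ \emph{good} if $\ell(v)=1$ and $r>\langle v^2\rangle>0$. In this case every $E\in M_H(v)$ is $\mu$-stable, because $\ell(v)=1$. It is also locally free. Otherwise $E^{\vee\vee}$ would be a simple sheaf whose Mukai vector has square at most $\langle v^2\rangle-2r<-2$.

\begin{lem}\label{lem:good}
Let $v$ be primitive with $\langle v^2\rangle>0$. There is an equivalence $\D(X)\simeq\D(X')$, with $X'=X$ or $\widehat X$, which takes $v$ to a good vector.
\end{lem}

\begin{proof}
Mukai's Fourier transform \cite{Mu1} exchanges $r$ and $a$ and preserves the divisibility of $\xi$. Using it and a line bundle, we may assume $r\neq0$. Put $\ell=\ell(v)$. By the Chinese remainder theorem there is $L\in\NS(X)$ such that $(\xi+rL)/\ell$ is non-zero modulo every prime dividing $\langle v^2\rangle$. Write
\[
v\ch(L)=r+(\xi+rL)+a'\omega .
\]
Then $a'\equiv a\bmod\ell$, and we can choose $L$ so that $|a'|>\langle v^2\rangle$. A prime dividing $a'$ and $\xi+rL$ divides $\langle v^2\rangle$. It therefore divides $\ell$, and then $a$, which is impossible. It remains to apply the Fourier transform, and a shift if $a'<0$.
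\end{proof}

\subsection{Families of categories}
Let $\cC=\Perf(C)$ be smooth and proper over $T$. The periodic cyclic homology $HP_0(C/T)$ is a vector bundle with a Gauss--Manin connection \cite{G}, and the negative cyclic homology $HN_0(C/T)$ is a subbundle \cite{Ma}. We say that the class of $E\in\cC_0$ \emph{remains Hodge} if the formal flat section through $\ch(E)$ is a section of $HN_0$. For $\cC_0=\D(X)$ this depends only on $v(E)$, and it defines the primitive sublattice $N(\cA)$.

An object $E$ is \emph{simple} if $\Ext^{<0}(E,E)=0$ and $\Hom(E,E)=\C$. Simple objects of the fibers form a $\mathbb G_m$-gerbe over a quasi-separated algebraic space $\Spl(\cC)$, locally of finite type over $T$ \cite[Thm.~3.6, Cor.~3.22]{TV}.

Let $\cE$ be a twisted analytic family of objects of $\cC_t$ on a compact complex manifold $K$. It defines a functor
\[
\Phi_\cE:\cC_t\to\Perf(K,\alpha),\qquad F\mapsto\RHom(\cE,F),
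\]
where $\alpha\in H^2(K,\cO_K^*)$.

\begin{lem}\label{lem:untwist}
Assume that $K$ is projective and that $\Perf(K,\alpha)$ has an object of non-zero rank. Then $\Perf(K,\alpha)$ has a fully faithful functor to $\D(Z)$ for a smooth projective variety $Z$.
\end{lem}

\begin{proof}
Taking the determinant of the object shows that $\alpha$ is torsion. By Gabber's theorem \cite{dJ} it is the class of a Severi--Brauer scheme $Z\to K$. Pull back to $Z$ and apply GAGA.
\end{proof}

\section{A criterion for geometricity}

\begin{prop}\label{prop:crit}
A smooth proper category $\cC$ with $1\in I(\cC)$ is geometric.
\end{prop}

\subsection{Cellular algebras}
Fix a smooth proper dg algebra $B$, and let $\Alg_B$ be the $\infty$-category of dg algebras with a map from $B$. For a $B$-bimodule $L$, let $\sT_B(L)$ be the tensor algebra.

\begin{defn}
A map in $\Alg_B$ is \emph{cellular} if it is a finite composite of pushouts of augmentations $\sT_B(L)\to B$, with $L$ a perfect bimodule. An algebra $R$ is \emph{cellular} if $B\to R$ is.
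\end{defn}

For example, $\sT_B(L)=B\sqcup_{\sT_B(L[-1])}B$ is cellular if $L$ is perfect.

\begin{lem}\label{lem:colim}
Cellular algebras are closed under finite colimits in $\Alg_B$.
\end{lem}

\begin{proof}
Cellular maps are stable under pushout, which settles finite coproducts. We claim that the codiagonal of a cellular map is cellular. The codiagonal of $\sT_B(L)\to B$ is $\sT_B(L[1])\to B$, and codiagonals commute with pushouts. For a composite $R_0\to R_1\to R_2$, the codiagonal factors as
\[
R_2\sqcup_{R_0}R_2\to R_2\sqcup_{R_1}R_2\to R_2,
\]
and the first map is a pushout of $R_1\sqcup_{R_0}R_1\to R_1$. This proves the claim.

The coequalizer of two maps $R\rightrightarrows R'$ is $R'\sqcup_{R\sqcup R}R$. By the claim it is cellular when $R$ and $R'$ are.
\end{proof}

\begin{lem}\label{lem:wall}
Let $B\to A$ be a map of smooth proper dg algebras. Assume that $[A]$ lies in the image of $K_0(B^{op}\otimes B)\to K_0(A^{op}\otimes A)$. Then $A$ is cellular.
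\end{lem}

\begin{proof}
Let $\Omega$ be the fiber of $A\otimes_BA\to A$. It is the bimodule which corepresents derivations of $A$ over $B$ \cite[7.3.5]{L}.

(1) $\sT_A(\Omega[1])$ is cellular: By (F2), applied to $A$ and $B$, $A$ is compact in $\Alg_B$. This category is generated under colimits by the compact objects $\sT_B(B\otimes B[k])$. By Lemma \ref{lem:colim} there are therefore a cellular algebra $R$ and maps $i:A\to R$, $p:R\to A$ with $pi\simeq\id$.

We now use Mather's trick. The coequalizers of $(\id_R,ip)$ and of $(\id_A,pi)$ are equivalent, since both are the colimit of the diagram $A\rightleftarrows R$ indexed by a cycle with two arrows. The first is cellular by Lemma \ref{lem:colim}.

The second is the coequalizer of $(\id_A,\id_A)$. A map from it to $C\in\Alg_B$ is a map $f:A\to C$ together with a loop at $f$. Such a loop is a lift of $f$ to $C^{S^1}$, which is the trivial square-zero extension $C\oplus C[-1]$. Thus it is a bimodule map $\Omega[1]\to C$. This is the universal property of $\sT_A(\Omega[1])$.

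(2) $A$ is cellular: Let $\mathcal D$ be the triangulated category generated by the bimodules $A\otimes_BL\otimes_BA$ with $L$ perfect. It contains $A\otimes A$, so it is dense among perfect $A$-bimodules. By (F3) and our assumption, $A\in\mathcal D$. Since $B$ is smooth, $A\otimes_BA\in\mathcal D$. Hence $\Omega\in\mathcal D$, and there are exact triangles
\[
A\otimes_BL_k\otimes_BA\to\Omega_k\to\Omega_{k+1}\qquad(0\leq k<s)
\]
with $L_k$ perfect, $\Omega_0=\Omega[1]$ and $\Omega_s=0$. Comparing universal properties, we get
\[
\sT_A(\Omega_{k+1})=\sT_A(\Omega_k)\sqcup_{\sT_B(L_k)}B .
\]
Hence $A=\sT_A(\Omega_s)$ is cellular.
\end{proof}

\subsection{Gluing}
For a functor $f:\Perf(B)\to\cQ$ and $V\in\Ind(\cQ)$, we set $V(f):=\RHom(f(B),V)\in\Mod(B)$.

\begin{lem}\label{lem:glue}
Assume that $\Perf(B)$ is geometric, and let $R$ be cellular. There are a geometric category $\cQ$, a functor $j:\Perf(B)\to\cQ$, a set $\cK$ of objects of $\cQ$ and an equivalence
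\[
\Mod(R)\simeq\cK^\perp\subset\Ind(\cQ)
\]
under which restriction to $B$ becomes $V\mapsto V(j)$.
\end{lem}

\begin{proof}
For $R=B$ take $\cQ=\Perf(B)$. Assume that we have $(\cQ,j,\cK)$ for $R$, and let $R'=R\sqcup_{\sT_B(L)}B$. Passing to modules turns this pushout into a fiber product \cite[4.8.5]{L}. So $\Mod(R')$ is the category of $V\in\cK^\perp$ equipped with a nullhomotopy of the action map
\[
\rho_V:V(j)\to\RHom_B(L,V(j))=V(j_L),\qquad j_L:=j(-\otimes_BL).
\]

We have $\Fun(\Perf(B),\cQ)=\Perf(B^{op})\otimes\cQ$. By Neeman's localization theorem \cite[Thm.~2.1]{N}, $\rho$ comes from a morphism $j_L\to j$ in the Verdier quotient of this category by the thick subcategory generated by $\Perf(B^{op})\otimes\cK$. Represent it by a roof $j_L\leftarrow j'\to j$, and let $c$ be the cone of $j'\to j$. For $V\in\cK^\perp$ we have $V(j_L)=V(j')$. Hence a nullhomotopy of $\rho_V$ is the same as a section of $V(c)\to V(j)$.

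Consider the category of triples $(V,W,\,W\to V(c))$ with $V\in\Ind(\cQ)$ and $W\in\Mod(B)$, and let $\cQ'$ be its category of compact objects. For $q\in\cQ$ and $b\in\Perf(B)$, the objects $(q,0)$ and $(c(b),b)$ corepresent $\RHom(q,V)$ and $\RHom(b,W)$. Thus $\cQ'$ is proper and has a semiorthogonal decomposition into $\cQ$ and $\Perf(B)$. By (F1) it is geometric.

Let $\cK'$ consist of $\cK$ and the cone of $(j(B),0)\to(c(B),B)$. A triple lies in $\cK'^\perp$ exactly when $V\in\cK^\perp$ and $W\to V(c)\to V(j)$ is an isomorphism. Such a triple is an object $V\in\cK^\perp$ with a section of $V(c)\to V(j)$. Hence $\cK'^\perp\simeq\Mod(R')$, and the functor $(j,0)$ gives restriction to $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
Write $[\id]=\sum_km_k[\Psi_k\Phi_k]$, with $\Phi_k:\cC\to\D(Z_k)$ and $\Psi_k:\D(Z_k)\to\cC$. The category
\[
\cB:=\Perf(\C)\oplus\bigoplus_k\D(Z_k)^{\oplus2}
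\]
is geometric by (F1). Define $F:\cB\to\cC$ on the summands by a generator of $\cC$, the functors $\Psi_k$ and the left adjoints of the $\Phi_k$.

If $b$ is a generator of $\cB$, then $F(b)$ is a generator of $\cC$. So $F$ is induction along the map $B\to A$ of their endomorphism algebras. The bimodule $A\otimes_BL\otimes_BA$ is the kernel of $F\circ(-\otimes_BL)\circ F^R$. Since $\Psi_k$ is a component of $F$ and $\Phi_k$ is a component of $F^R$, each $\Psi_k\Phi_k$ has this form. By Lemma \ref{lem:wall}, $A$ is cellular.

Lemma \ref{lem:glue} gives a fully faithful functor $\iota:\Mod(A)\to\Ind(\cQ)$ whose left adjoint preserves compact objects. Since $A$ is proper, $\RHom(q,\iota(V))$ is finite dimensional for $q\in\cQ$ and $V\in\Perf(A)$. Since $\cQ$ is smooth, $\iota(V)\in\cQ$. Thus $\cC$ embeds in $\cQ$.
\end{proof}

\section{The universal sheaf on $K_H(v)$}

\subsection{The multiplication map}
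Let $\cE$ be a twisted family of objects of a smooth proper category, parametrized by an irreducible symplectic manifold $K$ of dimension $2n$. Then $H^*(K,\cO_K)=\C[s]/(s^{n+1})$ with $\deg s=2$. Put $\Phi=\Phi_\cE$. Multiplication defines a morphism of bimodules
\begin{equation}\label{eq:mu}
\mu:\RHom(F,G)\otimes\tau_{<2n}\mathrm R\Gamma(K,\cO_K)\to\RHom(\Phi F,\Phi G).
\end{equation}

In the rest of this section $v$ is primitive of positive rank and $\langle v^2\rangle=2n+2\geq6$. We take for $K$ an albanese fiber of $M_H(v)$ and for $\cE$ the twisted universal sheaf.

\begin{lem}\label{lem:count}
$\mu$ is an isomorphism if, for all $x,y\in X$,
\begin{equation}\label{eq:star}
\dim\Ext^*(\Phi\cO_x,\Phi\cO_y)=
\begin{cases}4n,&x=y,\\0,&x\neq y.\end{cases}
\end{equation}
\end{lem}

\begin{proof}
The cone of $\mu$ is a complex on $X\times X$, so it suffices to check that its derived fibers vanish. By \eqref{eq:star}, we only need to show that $\mu$ is injective on cohomology for $F=G=\cO_x$.

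Let $\epsilon$ generate $\Ext^2(\cO_x,\cO_x)$. The space $\Ext^1(\cO_x,\cO_x)=T_xX$ acts on $\Phi\cO_x$ through the Atiyah class of $\cE$. Hence, up to a non-zero constant, $\tr\Phi(\epsilon)\in H^2(K,\cO_K)$ is the value at $x$ of the K\"unneth component of $\ch_2(\cE)$ in $H^2(\cO_K)\otimes H^0(\Omega_X^2)$. This component computes $\theta_v$ on $H^{0,2}(X)$. Therefore $\tr\Phi(\epsilon)$ is a non-zero multiple of $s$.

Let $z=\sum_jw_j\otimes s^{a_j}$ be homogeneous and non-zero, with $w_j\in\Ext^j(\cO_x,\cO_x)$ and $0\leq a_j<n$. Take the least $j$ with $w_j\neq0$, and choose $w'$ of degree $2-j$ with $w'w_j=\epsilon$. Then $w'$ kills the other terms, and
\[
s^{n-1-a_j}\tr\bigl(\Phi(w')\circ\mu(z)\bigr)=s^{n-1}\tr\Phi(\epsilon)\neq0 .
\]
Hence $\mu(z)\neq0$.
\end{proof}

\subsection{Generalized Kummer varieties}
Let $K_n\subset\operatorname{Hilb}_X^{n+1}$, $n\geq2$, be the generalized Kummer variety, and $\Psi:\D(X)\to\D(K_n)$ the functor whose kernel is the universal ideal sheaf. Meachan \cite{Me} proved that
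\begin{equation}\label{eq:meachan}
\Psi^R\Psi\cong\id\oplus\id[-2]\oplus\dots\oplus\id[-2n+2].
\end{equation}

\begin{lem}\label{lem:base}
Let $r>0$ and $n\geq2$. Assume that $\NS(X)=\Z H$ with $(H^2)=2r+2n+2$, and let $v=r+H+\omega$. Then \eqref{eq:star} holds.
\end{lem}

\begin{proof}
By \cite[Prop.~3.2]{Y}, the Fourier transform followed by the derived dual induces an isomorphism
\[
M_H(v)\cong M_{\widehat H}(1+\widehat H+r\widehat\omega),
\]
compatible with universal families. It takes $K$ to a generalized Kummer variety of $\widehat X$. Up to a line bundle on $K$, the functor $\Phi$ is therefore the composite of an equivalence $\D(X)\to\D(\widehat X)$ with $\Psi$. Now apply \eqref{eq:meachan}.
\end{proof}

\subsection{General cases}

\begin{prop}\label{prop:P}
If $v$ is good and $\langle v^2\rangle\geq6$, then $\mu$ is an isomorphism.
\end{prop}

\begin{proof}
We show that the truth of \eqref{eq:star} depends only on $r$ and $n$. The proposition then follows from Lemmas \ref{lem:count} and \ref{lem:base}.

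Regard $X$ as the oriented torus $\R^4/\Z^4$, and let $E$ be a smooth Hermitian bundle with Chern character $v$. Linear complex structures $I$ correspond to oriented positive planes $P_I\subset H^2(X,\R)$. Flat metrics $g$, up to scale, correspond to positive $3$-spaces $W_g$. The metric $g$ is K\"ahler for $I$ if and only if $P_I\subset W_g$. Call a subspace \emph{generic} if it is orthogonal to no non-zero integral class.

(1) Compact moduli spaces: Let $\fM_g$ be the space of gauge classes of unitary connections on $E$ whose curvature has constant trace and anti-self-dual trace-free part. For $P_I\subset W_g$, the $(0,1)$-part of such a connection makes $E$ a twisted holomorphic bundle, with twist given by the $(0,2)$-part of $\xi/r$. By the Hitchin--Kobayashi correspondence \cite{W}, \cite{Pg}, $\fM_g$ is the moduli space of $\mu$-polystable twisted bundles of this type.

Assume that $W_g$ is generic. A parallel subbundle $E_1$ of rank $0<r_1<r$ would give an anti-self-dual integral class $rc_1(E_1)-r_1\xi$. This class would vanish, contradicting $\ell(v)=1$. So all connections are irreducible, and the same holds for their Uhlenbeck limits. A limit with bubbles would be a simple twisted bundle with
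\[
\dim\Ext^1\leq\langle v^2\rangle-2r+2<0 .
\]
Hence $\fM_g$ is a compact manifold. Its $L^2$-metric is hyperk\"ahler.

(2) Changing $I$: Harmonic $1$-forms on $\fM_g$ are parallel. So the connected components $K$ of the albanese fibers are hyperk\"ahler submanifolds and do not depend on $I$.

The bundle $\cE_x\otimes\cE_y^\vee$ on $\fM_g$ has a natural unitary connection, which induces the holomorphic structure of the universal family for every $I$ \cite[Chap.~5]{BBH}. At a connection $\nabla$, its curvature on harmonic forms $a,b$ is obtained by evaluating $-2G_\nabla(\sum_i[a_i,b_i])$ at $x$ and $y$, where $G_\nabla$ is the Green operator \cite[5.2.3]{DK}. This expression is invariant under the unit quaternions, so the bundle is hyperholomorphic.

By Verbitsky \cite[Cor.~8.1]{V}, the dimensions of the cohomology groups of a hyperholomorphic bundle on a compact hyperk\"ahler manifold do not depend on the induced complex structure. Thus the validity of \eqref{eq:star} for all $K$, $x$, $y$ is a property of $W_g$.

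(3) Changing $g$: If $P_I$ is generic, then $\NS(X,I)=0$. The argument in (1) shows that our twisted bundles have no subsheaves of intermediate rank, so they are stable for every metric. The complex manifold $(\fM_g,I)$ and its universal family are then independent of $g$. Hence the property is the same for two $3$-spaces which share a generic plane.

Two nearby generic $3$-spaces have nearby bases $a,b,c$ and $a',b',c'$ in which each vector spans a generic line. They are joined by the chain of positive spaces
\[
\langle a,b,c\rangle,\quad\langle a',b,c\rangle,\quad\langle a',b',c\rangle,\quad\langle a',b',c'\rangle,
\]
whose consecutive members share a generic plane. The space of positive $3$-spaces is connected and the generic ones are dense. So the property holds for all generic $W_g$ or for none.

(4) Changing $E$: Tensoring $E$ by a line bundle with constant curvature does not affect the property. Neither does the action of $SL_4(\Z)$. Since $\ell(v)=1$, we may make $\xi$ primitive, and then bring it to the form $e_1\wedge e_2+k\,e_3\wedge e_4$. Here $2k\equiv\langle v^2\rangle\bmod 2r$, so a further twist gives $k=n+1$. The bundle $E$ is now determined by $r$ and $n$.

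Finally, for the given algebraic structure on $X$, choose a K\"ahler class close to $H$ and orthogonal to no non-zero class of $\NS(X)$. Then $W_g$ is generic and $\fM_g=M_H(v)$.
\end{proof}

\section{Noncommutative abelian surfaces}

\subsection{Deformation of moduli spaces}

\begin{lem}\label{lem:compact}
Let $\cC$ be smooth and proper over $T$. Let $M_0$ be a connected smooth projective variety which is open in $\Spl(\cC_0)$. Assume that $\Hom(E,E')=0$ for distinct $E,E'\in M_0$, and that $\Spl(\cC)\to T$ is smooth along $M_0$. Then, over an analytic neighborhood $U$ of $0$, there is a proper submersion $M\to U$ with central fiber $M_0$. It carries a twisted universal object, and its fibers are projective.
\end{lem}

\begin{proof}
The locus $\Gamma=\{\Hom(E,E')\neq0\}$ is closed in $\Spl(\cC)\times_T\Spl(\cC)$. Near the diagonal $\Delta$, a minimal model of $\RHom(E,E')$ begins in degree $0$ with a map $\cO\to\cO^d$. On the zero scheme of this map we get a homomorphism $E\to E'$, which is an isomorphism near $\Delta$. Hence the diagonal is an immersion and $\Delta$ is open in $\Gamma$.

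The closed set $\Gamma\setminus\Delta$ misses the compact set $M_0\times M_0$. So $M_0$ has an analytic neighborhood $M$ in $\Spl(\cC)$ such that $M\times_TM$ misses $\Gamma\setminus\Delta$. Then $M$ is Hausdorff. After shrinking, $M\to U$ is a proper submersion with central fiber $M_0$.

The fibers near $M_0$ are K\"ahler. They are Moishezon, since rational functions on $\Spl(\cC_t)$ restrict to meromorphic functions on the open subset $M_t$. Hence they are projective.
\end{proof}

From now on $\cA$ is a deformation of $\D(X)$. Let $v\in N(\cA)$ be primitive with $\langle v^2\rangle>0$. By Lemma \ref{lem:good}, we may change the identification of $\cA_0$ with the derived category of an abelian surface so that $v$ is good. For $E\in M_H(v)$, the trace map
\[
\Ext^2(E,E)\to HH_{-2}(X)=H^2(\cO_X)
\]
is an isomorphism by Serre duality. By Proposition \ref{prop:lift} and Lemma \ref{lem:compact}, $M_H(v)$ deforms to projective manifolds $M_t(v)$ parametrizing objects of $\cA_t$, for $t$ near $0$.

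\begin{prop}\label{prop:K}
Let $v\in N(\cA)$ be primitive with $\langle v^2\rangle=2n+2\geq6$. Then $n\in I(\cA_t)$ for $t$ near $0$.
\end{prop}

\begin{proof}
Choose a local section of the family $M_t(v)$. The relative albanese map is a submersion near the central fiber. Its fibers $K_t$ through the section therefore form a smooth proper family of projective irreducible symplectic manifolds, with $K_0=K_H(v)$.

Consider \eqref{eq:mu} for $K_t$, with $F=G=A_t$ the generator. Both sides are fibers of perfect complexes on $U$, because $h^i(\cO_{K_t})$ is constant. By Proposition \ref{prop:P}, $\mu$ is an isomorphism for $t=0$, hence for $t$ near $0$. Since $A_t$ generates $\cA_t$, it is then an isomorphism of bimodules.

For $E\in M_t(v)$, the rank of $\Phi E$ is $-\langle v^2\rangle\neq0$. By Lemma \ref{lem:untwist} we may regard $\Phi$ as a functor to $\D(Z)$, with $Z$ smooth and projective. It satisfies $\Phi^R\Phi\cong\bigoplus_{i=0}^{n-1}\id[-2i]$.
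\end{proof}

\subsection{Deformation of $X\times\widehat X$}
The equivalence used below is the one by which Mukai, Orlov and Polishchuk study derived categories of abelian varieties (see \cite[Chap.~9]{H}).

\begin{prop}\label{prop:J}
For $t$ near $0$ and all $G,G'\in\cA_t$, we have $\chi(G',G)\in I(\cA_t)$.
\end{prop}

\begin{proof}
A point $(z,L)$ of $J_0:=X\times\widehat X$ defines the autoequivalence $G\mapsto T_{z*}(G\otimes L)$ of $\D(X)$. Its kernel is a simple object of $\cA_0^{op}\otimes\cA_0$, and there are no non-zero maps between distinct kernels. The tangent space of $J_0$ maps isomorphically onto $HH^1(X)=H^0(T_X)\oplus H^1(\cO_X)$. Hence $J_0$ is open in $\Spl(\cA_0^{op}\otimes\cA_0)$.

All these kernels have the Chern character of $\cO_\Delta$. It remains Hodge, because the identity functor deforms. The trace of $\eta\in\Ext^2(\cO_\Delta,\cO_\Delta)=HH^2(X)$ is $(\eta\otimes1)\cap\ch(\cO_\Delta)$. The tensor $\ch(\cO_\Delta)$ is non-degenerate, and $HH_*(X)$ is free over $HH^*(X)$ since $K_X$ is trivial. So the trace is injective on $\Ext^2(\cO_\Delta,\cO_\Delta)$. Composing with an autoequivalence gives the same statement at every point of $J_0$.

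By Proposition \ref{prop:lift} and Lemma \ref{lem:compact}, $J_0$ deforms to projective manifolds $J_t$ carrying a twisted family $\mathbf g$ of endofunctors of $\cA_t$. Define
\[
\Theta_t:\cA_t^{op}\otimes\cA_t\to\Perf(J_t,\alpha),\qquad(G,F)\mapsto\RHom(\mathbf gG,F).
\]
The functor $\Theta_0$ pulls back $G^\vee\boxtimes F$ by the automorphism $(x,z)\mapsto(x,x+z)$ of $X\times X$, and then takes the Fourier transform in $x$. So $\Theta_0$ is an equivalence. Full faithfulness can be tested on a generator, where it is an open condition. Hence $\Theta_t$ is fully faithful for $t$ near $0$.

We may assume $\chi(G',G)\neq0$. This number is the rank of $\Theta_t(G',G)$. By Lemma \ref{lem:untwist} we may regard $\Theta_t(G,-)$ and $\Theta_t(G',-)$ as functors to $\D(Z)$. Full faithfulness gives
\[
\Theta_t(G,-)^R\circ\Theta_t(G',-)\cong\RHom(G',G)\otimes\id .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
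(1) Choose a primitive sublattice $N\subset N(\cA)$ of rank $2$ containing a primitive vector $v_1$ of positive square. Complete $v_1$ to a basis $v_1,v_2$. After adding a large multiple of $v_1$ to $v_2$, we have $\langle v_2^2\rangle>0$. Apply Proposition \ref{prop:J} to objects of $M_t(v_1)$ and $M_t(v_2)$. Euler characteristics are constant in families, so
\[
m:=\gcd\bigl(\langle v_1^2\rangle,\langle v_1,v_2\rangle,\langle v_2^2\rangle\bigr)\in I(\cA_t)
\]
for $t$ near $0$.

For $k\gg0$ the vectors
\[
v_1+2kv_2,\qquad 2kv_1+v_2,\qquad v_1+(2k+1)v_2
\]
are primitive, have square at least $6$, and represent the three non-zero classes of $N/2N$. If $m$ is odd, let $v$ be any of them. If $m$ is even, then $w\mapsto\langle w^2\rangle/2\bmod2$ is linear on $N/2N$, and we let $v$ be one of them in its kernel.

In both cases every prime dividing $m$ divides $\langle v^2\rangle/2$. Thus $n=\langle v^2\rangle/2-1$ is prime to $m$. By Proposition \ref{prop:K}, $n\in I(\cA_t)$ for $t$ near $0$. Hence $1\in I(\cA_t)$, and $\cA_t$ is geometric by Proposition \ref{prop:crit}.

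(2) Smooth proper dg algebras descend along filtered colimits of rings \cite{To}. So $T$ and $A$ are defined over a countable algebraically closed field $k\subset\C$. The neighborhood found in (1) contains a point $t$ lying over the generic point of $T_k$.

The variety $Y$ and the kernel of $\cA_t\to\D(Y)$ are defined over a finitely generated $\cO(T_k)$-subalgebra of $\C$. After localizing this algebra, the model of $Y$ is smooth and projective and the functor is fully faithful. Extending scalars to $\C$, we obtain the required embedding over a variety which dominates $T$. We restrict it to a locally closed subvariety which is \'etale over $T$. \qed

\begin{rem}
The argument needs both varieties. If $N=\langle2\rangle\oplus\langle2d\rangle$, then $m=2$. If $N$ is the root lattice $A_2$, then $n$ is even for every primitive $v\in N$.
\end{rem}

\section{Appendix: Lifting of simple objects}

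The following statement goes back to Mukai \cite{Mu2} and to Buchweitz and Flenner \cite{BF}. See \cite{Pr} for a treatment by cyclic homology, and \cite{P1}, \cite{P2} for families of geometric origin.

\begin{prop}\label{prop:lift}
Let $\cC=\Perf(C)$ be smooth and proper over $T$, and let $E$ be a smooth point of $\Spl(\cC_0)$. Assume that $\tr:\Ext^2(E,E)\to HH_{-2}(\cC_0)$ is injective and that the class of $E$ remains Hodge. Then $\Spl(\cC)\to T$ is smooth at $E$.
\end{prop}

We use two facts about a smooth proper dg algebra over a commutative $\C$-algebra $S$.
\begin{enumerate}
\item[(F4)] Its Hochschild homology is projective over $S$ and commutes with base change, and the Hodge-to-de Rham spectral sequence degenerates (Kaledin; see \cite[Thm.~1.3]{Ma}). In particular $HN_0\subset HP_0$.
\item[(F5)] Getzler's formula attaches to each derivation $\delta$ of $S$ an operator $\nabla_\delta$ on $HP_0$ satisfying the Leibniz rule. It is natural for dg functors, so it kills Chern characters. The induced map $HH_0\to HH_{-2}$ is, up to sign, the cap product with the Kodaira--Spencer class \cite{G}, \cite{S}.
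\end{enumerate}

\begin{proof}
Put $R=\C[[t]]$ and $R_k=R/(t^k)$.

(1) Reduction to arcs: The completed local ring of $\Spl(\cC)$ at $E$ is $\widehat\cO_{T,0}[[x_1,\dots,x_d]]/\mathfrak a$, where $d=\dim_E\Spl(\cC_0)$. Since the central fiber is smooth, every element of $\mathfrak a$ vanishes over $0\in T$.

Suppose $\mathfrak a\neq0$. Choose an arc on which $\mathfrak a$ has finite order $k$. It defines an $R_k$-point of $\Spl(\cC)$. Changing the $x_i$ by multiples of $t^k$ does not change the elements of $\mathfrak a$ modulo $t^{k+1}$. So this point does not lift to $R_{k+1}$ over the given arc in $T$.

It therefore suffices to pull back $C$ along an arc through $0$, and to show that every deformation $E_k$ of $E$ over $R_k$ lifts to $R_{k+1}$.

(2) The obstruction: Take $C$ semifree over $R$, with multiplication independent of $t$ and differential $d$. Then $\kappa=\partial_td$ represents the Kodaira--Spencer class in $HH^2(C/R)$. Take $E_k$ semifree, and lift its differential to an operator $D$ over $R_{k+1}$ satisfying the Leibniz rule. Then $D^2=t^k\mathrm{ob}$, and the class $\mathrm{ob}\in\Ext^2(E,E)$ is the obstruction to lifting. Differentiating, we get
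\[
[D,\partial_tD]=kt^{k-1}\mathrm{ob}\qquad\text{over }R_k .
\]
Up to sign, the left side represents the action of $\kappa$ on $E_k$. The trace is linear over Hochschild cohomology, so
\begin{equation}\label{eq:ob}
\kappa\cap\ch(E_k)=\pm kt^{k-1}\tr(\mathrm{ob})\quad\text{in }HH_{-2}(C/R)\otimes R_k .
\end{equation}

(3) Vanishing: The free module $HP_0(C/R)$ has a flat basis. Let $\sigma$ be the flat section through $\ch(E)$. By assumption $\sigma\in HN_0$, and by (F5) its image $\bar\sigma\in HH_0$ satisfies $\kappa\cap\bar\sigma=0$.

The derivation $t\partial_t$ acts on $R_k$. The kernel of $\nabla_{t\partial_t}$ on $HP_0(C/R)\otimes R_k$ is the $\C$-span of the flat basis, so its elements are determined by their values at $t=0$. Both $\ch(E_k)$ and $\sigma$ lie in this kernel. Hence they are equal in $HP_0\otimes R_k$. By (F4), $\ch(E_k)=\bar\sigma$ in $HH_0\otimes R_k$.

Thus the left side of \eqref{eq:ob} vanishes. Since $HH_{-2}(C/R)$ is free, $\tr(\mathrm{ob})=0$. Therefore $\mathrm{ob}=0$.
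\end{proof}

\end{document}
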